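\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ld}{{}^L}
\newcommand{\FS}{\rho^{\mathrm{FS}}}
\newcommand{\Kal}{\rho^{\mathrm{Kal}}}
\newcommand{\Red}{\rho^{\mathrm{red}}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
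\DeclareMathOperator{\Lie}{Lie}

\title[Functoriality for singular supercuspidals]{Local Langlands functoriality for singular supercuspidals: reduction to depth zero on the full Weil group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a tame reductive group over a $p$-adic field, with $p$ prime to the order of the Weyl group. Cotner and Feng computed the Fargues--Scholze parameters of all supercuspidal representations on inertia, and controlled Frobenius for the non-singular ones. We remove the non-singularity hypothesis. Our main result is a formula, valid on the whole Weil group, which determines the parameter of any supercuspidal representation from that of its depth zero part. For Yu data with unramified twisted Levi subgroup, it says that the Fargues--Scholze correspondence commutes exactly with reduction to depth zero. In general, it shows that exact commutation is equivalent to its non-singular case.
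\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the image of Frobenius under the Fargues--Scholze parameter $\FS(\pi)$ of a singular supercuspidal representation $\pi$.

Throughout, $F$ is a finite extension of $\Q_p$ and $G$ is a connected reductive $F$-group which splits over a tame extension. We assume that $p$ does not divide the order of the absolute Weyl group of $G$. There is no other condition on $p$, on the residue field, or on the ramification of $F$. Let $\ell\neq p$ be a prime and let $k\in\{\ol\Q_\ell,\ol\F_\ell\}$.

\subsection{The main theorems}

Every irreducible cuspidal $k$-representation of $G(F)$ is the representation $\pi(\Psi)$ attached by the twisted Yu construction \cite{Yu01,FKS23} to a normalized datum $\Psi=((G^i),x,(r_i),\tau,(\phi_i))$. This datum also gives a depth zero cuspidal representation $\pi_0=\cInd\tau$ of $G^0(F)$, a character $\phi=\prod_i\phi_i|_{G^0(F)}$, and, through the $\chi$-data of \cite[\S4.2]{FKS23}, an L-embedding $\ld j\colon\ld G^0\to\ld G$. Reduction to depth zero predicts that $\FS(\pi(\Psi))$ is
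\[
\Red(\Psi)=\bigl(\ld j\circ\FS(\pi_0\otimes\phi)\bigr)^{\mathrm{ss}}.
\]
For non-singular $\Psi$ this is Kaletha's parameter $\Kal(\Psi)$.

Cotner and Feng \cite[Theorem 1.1.1]{CF26b} compute $\FS(\pi(\Psi))$ on inertia for every $\Psi$. For non-singular $\Psi$ they also show that it agrees with $\Kal(\Psi)$ on the Weil group of an explicit unramified extension $F_N$, with $N=1$ if $G^0$ contains a maximally unramified maximal torus of $G$. Their theorem does not compute any power of Frobenius when $\Psi$ is singular.

To state our result, take $k=\ol\Q_\ell$ and choose an inner twist $(G',M')$ of $(G,G^0)$ with $M'$ quasi-split. Let $\sigma$ be any non-singular depth zero supercuspidal representation of a Levi subgroup of $M'$ whose Fargues--Scholze parameter in $\ld G^0$ is that of $\pi_0$; such a $\sigma$ exists. Apply Yu's construction to $\sigma$ and the restrictions of the $\phi_i$, with the explicit tame twist of \S\ref{ss:levi}. The result is a non-singular supercuspidal representation $\pi^{\mathrm{ns}}$ of a Levi subgroup $L$ of $G'$.

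\begin{thm}\label{thm:main}
Let $\Psi$ be a normalized irreducible Yu datum for $G$ over $k$, singular or not.
\begin{enumerate}
\item If $k=\ol\Q_\ell$, then on the whole Weil group $W_F$ we have
\[
\FS(\pi(\Psi))\sim\ld j_{L,G}\circ\FS(\pi^{\mathrm{ns}})\qquad\text{and}\qquad\Red(\Psi)\sim\ld j_{L,G}\circ\Kal(\pi^{\mathrm{ns}}).
\]
\item If $G^0$ contains a maximally unramified maximal torus of $G$, then $\FS(\pi(\Psi))\sim\Red(\Psi)$.
\item In general $\FS(\pi(\Psi))|_{W_{F_N}}\sim\Red(\Psi)|_{W_{F_N}}$. Here $N$ is the least common multiple of the integers attached by \cite[Theorem 10.1.1(2)]{CF26b} to the maximally unramified maximal tori of $M'$, viewed as tori of $G'$.
\end{enumerate}
\end{thm}

We prove this for non-supercuspidal representations too (Theorem~\ref{thm:pairs}). The following consequences depend on part (1) being an identity on all of $W_F$.

\begin{cor}\label{cor:main}
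Let $k=\ol\Q_\ell$.
\begin{enumerate}
\item Yu's construction respects Fargues--Scholze packets: for fixed $(G^i)$ and $(\phi_i)$, the parameter $\FS(\pi(\Psi))$ depends only on $\FS(\pi_0)$.
\item We have $\FS(\pi(\Psi))\sim\Red(\Psi)$ for all $G$ and $\Psi$ as above if and only if $\FS$ and $\Kal$ agree on the non-singular supercuspidal representations of all such $G$.
\end{enumerate}
\end{cor}

The same method shows that $\FS$ is the only stable extension of its non-singular part.

\begin{thm}\label{thm:unique}
Let $\rho$ attach a semisimple L-parameter to each irreducible $\ol\Q_\ell$-representation of each inner form of each Levi subgroup of the quasi-split form of $G$. Suppose that $\rho$ is compatible with normalized parabolic induction, and that the components of a stable pair of virtual characters (\S\ref{ss:pairs}) along the fibers of $\rho$ are stable pairs. If $\rho=\FS$ on non-singular supercuspidal representations, then $\rho=\FS$.
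\end{thm}

\begin{remark}
We do not prove that one can always take $N=1$. What we show is that singular representations create no discrepancy beyond the one which \cite{CF26b} leaves open for non-singular representations. Unlike \cite{CF26b}, we need $F$ to have characteristic $0$.
\end{remark}

\subsection{Related work}

The closest earlier work is \cite{CF26a,CF26b}, which supplies the base case of our induction. Fu \cite{Fu26} compares $\FS$ with the DeBacker--Reeder correspondence for regular depth zero supercuspidals of unramified groups. Reduction to depth zero is established for Hecke algebras in \cite{AFMO24} and for $\ol\Z[1/p]$-blocks by Dat--Fintzen \cite{DF26}, who discuss its relation to $\FS$ in their \S4.4.6. Our functor $R$ is in the spirit of these equivalences. Mishra \cite{Mis26} uses reduction to depth zero to construct a bijective correspondence for large $p$, depending on a normalization.

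Fintzen--Kaletha \cite{FK26} explain the sign character of \cite{FKS23} through the symplectic space $\Lie(G)/\Lie(G^0)$. Lemma~\ref{lem:sign} is a version of their comparison, which we prove in the form we need. The stability of excursion operators, our other main input, is due to Hansen \cite{Han26}, building on \cite{HKW22,Fu25}. Proving stability by Fourier transform follows \cite{KV06,DR09,FKS23}, where regular or non-singular representations are treated under stronger hypotheses. The eigenvalue argument in Lemma~\ref{lem:green} is a device familiar from Waldspurger's work.

\subsection{Discussion of the proofs}

Put $M=G^0$. We construct a functor $R$ from representations of $G(F)$ to depth zero representations of $M(F)$ which is compatible with Jacquet functors and with stability. Both compatibilities must hold with no unknown unramified twist. We achieve this by taking all the finite Weil representations in Yu's construction from a single $p$-adic Weil representation of $M(F)$.

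Now fix parameters $\rho$ for $G$ and $\rho_0$ for $M$. Consider the constituents with parameter $\rho_0$ of the representations $R(V)$, where $V$ has parameter $\rho$. If one of them is not supercuspidal, we pass to a Levi subgroup. Otherwise Hansen's theorem produces a stable combination of them, with positive coefficients, on $M'$. The key point (Theorem~\ref{thm:singular}) is that a positive combination of singular depth zero supercuspidals of a quasi-split group is never stable. So the process ends at a non-singular representation.

\subsection{Outline of the paper}

In \S\ref{s:notation} we fix notation. In \S\ref{s:R} we construct $R$, and in \S\ref{s:stab} we prove its compatibility with stability. In \S\ref{s:zero} we study stable combinations of depth zero supercuspidals. The main theorems are deduced in \S\ref{s:calc}.

\section{Notation and conventions}\label{s:notation}

\subsection{Fields and groups}
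The residue field of $F$ is $\F_q$, its Galois group is $\Gamma$, and $F_n/F$ is unramified of degree $n$. We fix a character $\psi$ of $F$ which is trivial on the maximal ideal but not on the integers. We may assume that $G$ is not a torus, so $p$ is odd. We identify $\ol\Q_\ell$ with $\mathbf C$, and representations are complex unless we say otherwise.

For a reductive group $H$, let $e(H)$ be its Kottwitz sign and $H^s$ the centralizer of $s$. For $y$ in the building $\cB(H)$, let $H_y$ be the stabilizer in $H(F)$ of the image of $y$ in the reduced building. We write $H_{y,r}$ for the Moy--Prasad subgroups and $\ol H_y$ for the connected reductive quotient.

\subsection{L-embeddings}
A root or weight $\alpha$ has a field of definition $F_\alpha$. It is \emph{symmetric} if $-\alpha\in\Gamma\alpha$, and then $F_\alpha/F_{\pm\alpha}$ is quadratic, with norm one group $F_\alpha^1$. Products over roots are taken over orbits of $\Gamma\times\{\pm1\}$. A set of $\chi$-data for a maximal torus $T$ gives an embedding $\ld j_\chi\colon\ld T\to\ld G$ \cite{LS87}. If $\zeta\chi$ is another, then by \cite[\S\S4.6, 5.2]{Kal19}
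\begin{equation}\label{eq:zeta}
\ld j_{\zeta\chi}\circ\ld\theta\sim\ld j_\chi\circ\ld(\theta\zeta_T),\qquad
\zeta_T(t)=\prod_{\alpha\ \mathrm{asym}}\zeta_\alpha(\alpha(t))\prod_{\alpha\ \mathrm{sym}}\zeta_\alpha(b_\alpha),\quad b_\alpha/\ol b_\alpha=\alpha(t).
\end{equation}
For a twisted Levi subgroup $M$, a set of $\chi$-data for the nonzero weights of $Z(M)^\circ$ on $\Lie G$ inflates, by composition with norms, to the roots outside $M$ of any $T\subset M$. It gives an embedding $\ld j_\chi\colon\ld M\to\ld G$ such that $\ld j_\chi\circ\ld j_{\chi^0}\sim\ld j_{\chi^0\cup\chi}$ for all $\chi$-data $\chi^0$ for $T\subset M$ \cite[\S6]{Kal21a}.

\subsection{The results of Cotner--Feng}\label{ss:CF}
A depth zero supercuspidal representation $\sigma$ of $M(F)$ is \emph{non-singular} if $\sigma^{M_{y,0+}}$ pairs nontrivially with a Deligne--Lusztig character $R_T(\theta)$, where $T$ is an elliptic maximally unramified maximal torus with vertex $y$ and $\theta$ is $F$-non-singular \cite[\S3.1]{Kal21b}. A Yu datum is non-singular if $\pi_0$ is. Besides the formal properties of $\FS$ in \cite[Theorem I.9.6]{FS}, we use the following parts of \cite[Theorems 10.1.1, 10.2.1]{CF26b}.
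\begin{itemize}
\item[(CF1)] If $\Psi$ is non-singular with torus $T$, then $\FS(\pi(\Psi))$ and $\Kal(\Psi)$ are conjugate on $W_{F_N}$. The integer $N$ depends only on $T\subset Z_G(T_0)$, where $T_0$ is the maximal unramified subtorus of $T$. It is $1$ if $T$ is maximally unramified in $G$, in particular in depth zero.
\item[(CF2)] $\FS(\pi(\Psi))$ is irreducible if and only if $\Psi$ is non-singular.
\item[(CF3)] $\FS$ has finite fibers and preserves depth.
\end{itemize}

\section{Weil representations and reduction to depth zero}\label{s:R}

\subsection{Wild data}
A \emph{wild datum} $\D=((G^i),(r_i),(\phi_i),\chi)$ consists of the positive depth part of a normalized Yu datum and tame unitary $\chi$-data $\chi$ for the weights of $Z(G^0)^\circ$. Thus $M=G^0\subset\dots\subset G^d=G$ are tame twisted Levi subgroups, repetitions being allowed, and $Z(M)/Z(G)$ is anisotropic. The character $\phi_i$ of $G^i(F)$ is trivial on the simply connected cover of the derived group. For $i<d$ it is $G^{i+1}$-generic of depth $r_i$, represented by some $X_i\in\Lie^*(G^i)^{G^i}$. We write $\chi''$ for the particular $\chi$-data which \cite[\S4.2]{FKS23} attaches to the $X_i$. Let $\ld j_\D\colon\ld M\to\ld G$ be the twist of $\ld j_\chi$ by the parameter of $\phi=\prod\phi_i|_{M(F)}$.

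Let $\n^i$ be the $G^i$-stable complement of $\Lie G^i$ in $\Lie G^{i+1}$, with the symplectic form $\langle v,w\rangle=X_i([v,w])$. Let $\n$ be the orthogonal sum of the $\n^i$. Its smooth Heisenberg representation $(\eta,\cS)$ satisfies $\eta(v)\eta(w)=\psi(\frac12\langle v,w\rangle)\eta(v+w)$. For $y\in\cB(M)$, the lattices
\[
\Lambda_y=\bigoplus_i\n^i_{y,r_i/2}\quad\supset\quad\Lambda_y^+=\bigoplus_i\n^i_{y,r_i/2+}
\]
are dual to each other. So $\cS_y=\cS^{\Lambda_y^+}$ is the Heisenberg representation of $\Lambda_y/\Lambda_y^+$.

\subsection{The Weil representation}
Let $g$ be an automorphism of a symplectic space $W$ without the eigenvalue $1$. A direct calculation shows that an operator which conjugates each $\eta(w)$ to $\eta(gw)$ has the form
\begin{equation}\label{eq:weyl}
\Theta\cdot\int_W\psi\bigl(-\tfrac12\langle gv,v\rangle\bigr)\,\eta(w)\,dw,\qquad v=(g-1)^{-1}w,
\end{equation}
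with $dw$ self-dual. We call the scalar $\Theta$ its \emph{character}; it is multiplicative in orthogonal sums.

Let $T\subset M$ be a maximal torus. For a symmetric root $\alpha$ in $\n^i$, put $a_\alpha=X_i(H_\alpha)$, where $H_\alpha=d\alpha^\vee(1)$. If $E_\alpha$ is a root vector over $F_\alpha$, then $[E_\alpha,\ol E_\alpha]=b H_\alpha$ with $b\in F_{\pm\alpha}^\times$, and $f(\alpha)=\chi_\alpha(b)$ is the toral invariant of \cite[\S4]{Kal15}. Let $\lambda_\alpha$ be the Weil index of the norm form of $F_\alpha/F_{\pm\alpha}$ for $\psi\circ\Tr$. This is Langlands' constant, and $\lambda_\alpha^2=\chi_\alpha(-1)$.

\begin{lemma}\label{lem:weil}
There is a unitary action $\omega$ of $M(F)$ on $\cS$, compatible with its action on $\n$, with the following property. For every maximal torus $T\subset M$, the root decomposition of $\n$ gives $\omega|_{T(F)}=\bigotimes_\alpha\omega_\alpha\circ\alpha$. For asymmetric $\alpha$, the factor $\omega_\alpha$ is $\chi_\alpha$ times the unitary dilation action of $F_\alpha^\times$ on $C_c^\infty(F_\alpha)$. For symmetric $\alpha$, it is the representation of $F_\alpha^1$ with character
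\[
\Theta_\alpha(g)=\lambda_\alpha f(\alpha)\,\chi_\alpha\bigl(a_\alpha(g-1)\bigr)\,|g-1|^{-1/2}\qquad(g\ne1).
\]
\end{lemma}

\begin{proof}
Decompose $\n$ according to the orbits of weights $\beta$ of $Z(M)^\circ$. An asymmetric orbit gives a polarized space $\n_\beta\oplus\n_{-\beta}$, for which we use the unitary geometric action times $\chi_\beta\circ\det_{\n_\beta}$.

A symmetric orbit gives a skew-hermitian space $W$ over $F_\beta$, on which $M$ acts unitarily. The Heisenberg representation of $W\oplus(-W)$ is $\cS_W\otimes\cS_W^\vee$. By \cite{Kud94}, the group $\mathrm U(W\oplus -W)$ acts on it so that the stabilizer $P$ of the diagonal $\Delta$ transforms the trace functional by a positive character times $\chi_\beta^{\pm1}\circ\det$, with either choice of sign. Let $h$ lie in the open double coset of $P$. The integral over $\Delta$ of the $h$-translate of the trace is a multiple of the trace. By $P\times P$-equivariance, for the appropriate sign this multiple is $C\chi_\beta(x(h))|x(h)|^{-1/2}$, where $x(h)$ is the determinant of $h\colon\Delta\to(W\oplus-W)/\Delta$. Taking $h=(g,1)$, we get an action of $\mathrm U(W)$ on $\cS_W$ with character $C\chi_\beta(\det(g-1))|\det(g-1)|^{-1/2}$.

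Restricting to a maximal torus of $\mathrm U(W)$ proves the lemma up to the value of the constant in $\Theta_\alpha$. To find it, take $g\in F_\alpha^1$ close to $1$ and apply \eqref{eq:weyl} to the vector fixed by a self-dual lattice. That vector is fixed by $g$, so the phase of $\Theta_\alpha(g)$ is the Weil index of $\frac12\langle gv,v\rangle$. For $v=zE_\alpha+\ol z\ol E_\alpha$ this form is $\Tr_{F_{\pm\alpha}/F}(\frac12(g-\ol g)a_\alpha b\,z\ol z)$. Its Weil index is $\lambda_\alpha f(\alpha)\chi_\alpha(a_\alpha(g-1))$.
\end{proof}

\begin{lemma}\label{lem:trace}
Suppose that $s\in M_y$ acts on $\n$ with finite order prime to $p$, and let $T\subset M$ be any maximal torus containing $s$. Then $\Tr(\omega(s)|\cS_y)=c(s)\,\delta(s,y)$, where
\[
\delta(s,y)=|(\Lambda_y/\Lambda_y^+)^s|^{1/2},\qquad
c(s)=\prod_{\alpha\ \mathrm{asym}}\chi_\alpha(\alpha(s))\prod_{\alpha\ \mathrm{sym},\ \alpha(s)\neq1}\Theta_\alpha(\alpha(s)).
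\]
\end{lemma}

\begin{proof}
Write $\n=\n^s\oplus W$, compatibly with the lattices. The first factor of $\cS$ contributes $\delta(s,y)$. On the second, $s$ is given by \eqref{eq:weyl} with $\Theta=c(s)$. The trace of $\eta(w)$ times the projector onto the $\Lambda_y^+$-invariants is the density of the Haar probability measure of $\Lambda_y^+\cap W$. Since $s-1$ is an automorphism of this lattice, the factor $\psi(-\frac12\langle sv,v\rangle)$ is $1$ on it.
\end{proof}

\subsection{Sign characters}\label{ss:sign}
Put $J_y=G^1_{y,r_0/2}\cdots G^d_{y,r_{d-1}/2}$, and define $J_y^+$ using the depths $r_i/2+$. The twisted Yu construction uses a representation $\kappa_y^{\mathrm{FKS}}$ of $K_y=M_yJ_y$, which we realize on $\cS_y$ by Yu's special isomorphisms \cite[\S11]{Yu01}. The subgroup $M_y$ acts by $\phi\epsilon_y$ times the finite Weil representation of \cite{Ger77}, where $\epsilon_y$ is the sign character of \cite{FKS23}. The subgroup $M_{y,0+}J_y^+$ acts by a character $\theta_y=\prod\wh\phi_i$.

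We say that $y'$ is \emph{near} $y$ if it lies in a sufficiently small neighborhood of $y$. Then $M_{y'}\subset M_y$, $M_{y,0+}\subset M_{y',0+}$, $J_{y'}\subset J_y$ and $\cS_{y'}\subset\cS_y$.

\begin{lemma}\label{lem:sign}
If $\chi=\chi''$, then $M_y$ acts in $\kappa_y^{\mathrm{FKS}}$ by $\phi\,\omega$.
\end{lemma}

\begin{proof}
After removing $\phi$, the two actions differ by a character, and both come from the adjoint group. So assume that $G$ is adjoint; then $M_y$ is compact. A pro-$p$ element lies in $M_{y',0+}$ for some $y'$ near $y$. It acts trivially on $\cS_{y'}$ in the finite Weil representation by \cite[Theorem 2.4(b)]{Ger77}. It also does so in $\omega$, by the lattice model, because $\chi$ is tame and the metaplectic cover splits uniquely over a pro-$p$ group.

An element $s$ of order prime to $p$ lies in a maximal torus $T$ with $y\in\cB(T)$. On $T$ we have $\epsilon_y=\epsilon_\sharp\epsilon_f\epsilon_\flat$ \cite[\S3]{FKS23}, with the following factors.
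\begin{itemize}
\item $\epsilon_\sharp$ is the product of the quadratic characters $\mathrm{sgn}(\alpha(s))$ over the asymmetric and unramified symmetric roots occurring in $\Lambda_y/\Lambda_y^+$.
\item $\epsilon_f$ is the product of the $f(\alpha)$ over the ramified symmetric roots with $\alpha(s)=-1$.
\item $\epsilon_\flat$ is the character $\zeta_T$ for $\zeta=\chi''/\chi'$, by the root by root calculation in \cite[\S4.2]{FKS23}. Here $\chi'_\alpha$ is trivial if $\alpha$ is asymmetric, unramified if $\alpha$ is unramified symmetric, and otherwise tame with $\chi'_\alpha(2a_\alpha)=\lambda_\alpha$.
\end{itemize}
By Lemma~\ref{lem:weil}, multiplying the $\chi$-data by $\zeta$ multiplies $\bigotimes\omega_\alpha$ by $\zeta_T$. So we must show that, for $\chi'$, this representation is the twist of the finite Weil representation by $\epsilon_\sharp\epsilon_f$.

Suppose that $\alpha$ is not ramified symmetric. By Lemma~\ref{lem:trace}, the trace of $\omega_\alpha(g)$ is constant on the nontrivial $g$ of order prime to $p$. The finite Weil character at $g$ is a constant times $\mathrm{sgn}(g)$ if $\alpha$ occurs in $\Lambda_y/\Lambda_y^+$, and is $1$ otherwise \cite[Corollary 4.8.1]{Ger77}. For asymmetric $\alpha$ both constants are $1$. For symmetric $\alpha$ they agree, since a character of a group of order at least $4$ which is constant off the identity is trivial. This gives $\epsilon_\sharp$.

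A ramified symmetric root does not occur in $\Lambda_y/\Lambda_y^+$, since it would contribute a symplectic line. It has $\alpha(s)=\pm1$, and $\Theta_\alpha(-1)=\lambda_\alpha f(\alpha)\chi'_\alpha(-2a_\alpha)=f(\alpha)$. This gives $\epsilon_f$.
\end{proof}

For general $\chi$, the representation $\omega$ is the twist of the one for $\chi''$ by a depth zero character $\zeta_M$ of $M(F)$, whose restriction to each $T$ is $\zeta_T$ for $\zeta=\chi/\chi''$. Put $\kappa_y=\kappa_y^{\mathrm{FKS}}\otimes\zeta_M$, so that $M_y$ always acts by $\phi\,\omega$. For a depth zero supercuspidal $\sigma=\cInd_{M_y}^{M(F)}\tau$, put
\[
\pi(\D,\sigma)=\cInd_{K_y}^{G(F)}(\tau\otimes\kappa_y).
\]
This is the irreducible representation attached to the Yu datum with depth zero term $\tau\otimes\zeta_M$.

\subsection{The functor $R$}

\begin{prop}\label{prop:R}
There is an exact functor $R$ from smooth representations of $G(F)$ to depth zero representations of $M(F)$ with
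\[
R(V)^{M_{y,0+}}=V_y:=\Hom_{M_{y,0+}J_y}(\kappa_y,V)\qquad\text{for all }y\in\cB(M).
\]
It preserves finite length. If $V$ is irreducible and $\sigma$ is a supercuspidal subquotient of $R(V)$, then $V\cong\pi(\D,\sigma)$; conversely $\sigma\subset R(\pi(\D,\sigma))$. If $\D$ is defined over $\ol\Z_\ell$, then so is $R$, compatibly with change of coefficients.
\end{prop}

\begin{proof}
An element $m\in M(F)$ maps $V_y$ to $V_{my}$ by $f\mapsto m\circ f\circ(\phi\,\omega)(m)^{-1}$. Let $y'$ be near $y$. Then $K_{y'}$ acts on $\cS_{y'}\subset\cS_y$ by $\kappa_{y'}$. This is clear for $M_{y'}$. For $J_{y'}$ it holds because the special isomorphisms and the characters $\wh\phi_i$ are given on root groups, over a splitting field, by formulas independent of the point. Comparing dimensions gives
\begin{equation}\label{eq:ind}
\cS_y=\Ind_{UJ_{y'}}^{UJ_y}\cS_{y'}\qquad\text{for }U=M_{y,0+}\text{ and }U=M_{y',0+}.
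\end{equation}
So restriction to $\cS_{y'}$ is an isomorphism $(V_y)^{M_{y',0+}}\cong V_{y'}$. These isomorphisms are transitive and $M(F)$-equivariant. Along a facet they make the $V_y$ a local system, which is constant as the facet is convex. We obtain an equivariant coefficient system of level zero on the reduced building. By \cite{Lan21}, the functor $W\mapsto(W^{M_{y,0+}})_y$ is an equivalence from depth zero representations to such systems, for any coefficient ring in which $p$ is invertible. This defines $R$.

An admissible depth zero representation has finite length. For irreducible $V$, the representation $V_y$ of $M_y$ is semisimple, so the assertions about $\sigma$ follow from Frobenius reciprocity.
\end{proof}

\subsection{Compatibility with parabolic induction}\label{ss:levi}
Let $P^0=L^0U^0$ be a parabolic subgroup of $M$, and let $L$ be the centralizer in $G$ of the split center of $L^0$. Choose a parabolic $P=LU$ with $P\cap M=P^0$, and put $\n^+=\n\cap\Lie U$. Inflate $\chi$ to the weights of $Z(L^0)^\circ$ on $\n$, and define a depth zero character of $L^0(F)$ by
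\[
\zeta_L(l)=\prod_\beta\chi_\beta(\det(l|\n_\beta)),
\]
where $\beta$ runs over the $\Gamma$-orbits of weights in $\n^+$. Let $\D_L$ be the wild datum for $L$ obtained by restricting $\D$ and multiplying $\phi_0$ by $\zeta_L$. This construction is transitive in $L$. We write $r_P$ for the normalized Jacquet functor.

\begin{prop}\label{prop:levi}
\begin{enumerate}
\item There is a natural injection $r_{P^0}R(V)\to R_L(r_PV)$.
\item If $\sigma$ is a non-singular depth zero supercuspidal representation of $L^0(F)$, then
\[
\ld j_{L,G}\circ\Kal(\pi(\D_L,\sigma))\sim\ld j_\D\circ\ld j_{L^0,M}\circ\FS(\sigma).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) The space of coinvariants $\cS_{\n^+}$ is the Heisenberg representation $\cS_L$ of $\n\cap\Lie L$. The group $U^0(F)$ acts trivially on it, and $L^0(F)$ acts by $\omega_L\otimes\zeta_L|\det_{\n^+}|^{1/2}$, as one checks on maximal tori by Lemma~\ref{lem:weil}. The image of $\cS_y$ is $(\cS_y)_{\Lambda_y\cap\n^+}=\cS_{L,y}$.

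For $y\in\cB(L^0)$ and $f\in V_y$, the composite $\cS_y\to V\to V_U$ factors through $\cS_{L,y}$. Since $\Lie U=\n^+\oplus\Lie U^0$, we get maps
\[
V_y\longrightarrow(r_PV)_y\otimes|{\textstyle\det_{\Lie U^0}}|^{1/2}.
\]
They are $L^0(F)$-equivariant, commute with restriction to nearby points, and factor through the coinvariants of $U^0(F)\cap M_y$. By \cite[Proposition 6.7]{MP96}, these coinvariants are $(R(V)_{U^0})^{L^0_{y,0+}}$. So we have a morphism of coefficient systems, and hence of representations. Each vertex of the reduced building of $L^0$ lifts to a point $y$ which is generic in the sense of Kim--Yu. There the map is injective, because $V\to V_U$ is injective on $\theta_y$-isotypic vectors \cite[Theorem 6.3]{KY17}.

(2) Let $(T,\theta)$ be the pair of $\sigma$, and let $\chi^0$ be the unramified $\chi$-data for $T\subset M$, trivial on asymmetric roots. By (CF1), the right side is $\ld j_{\chi^0\cup\chi}\circ\ld(\theta\phi)$. The left side is $\ld j_{\chi^0\cup\chi_1}\circ\ld(\theta\phi\zeta_L\zeta_{L^0})$. Here $\chi_1$ is the $\chi''$ of $\D_L$, extended trivially to the roots outside $L$, and $\zeta_{L^0}$ is the character of \S\ref{ss:sign} for $\D_L$. On $T(F)$, the character $\zeta_L\zeta_{L^0}$ is $\zeta_T$ for $\zeta=\chi/\chi_1$. Now apply \eqref{eq:zeta}.
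\end{proof}

\section{Compatibility with stability}\label{s:stab}

\subsection{The setting}\label{ss:pairs}
Until \S\ref{ss:calc} we assume that $G_\der$ is simply connected. Then so is each $G^i_\der$, and centralizers of semisimple elements are connected. Let $\Xi$ be the image of the cocharacter lattice of the split center of $G$ under evaluation at a uniformizer. We assume that $\phi$ and all representations are trivial on $\Xi$, and we take groups of points modulo $\Xi$. Each $M_y$ is then compact.

Since $Z(M)/Z(G)$ is an anisotropic torus, its $\mathrm H^2$ vanishes. So twisting by a suitable cocycle in $M/Z(G)$ gives a pair $(G',M')$ with $M'$ quasi-split. The datum $\D$ transfers to $G'$.

Measures will be smooth and compactly supported. For a measure $\mu$ on a reductive group or Lie algebra, let $[\mu]$ be its pushforward to the $F$-points of the Chevalley quotient, which is common to all inner forms. A pair of measures on inner forms $H,H'$ is \emph{null} if $[\mu]+[\mu']=0$. A pair of virtual characters $(\Theta,\Theta')$ is \emph{stable} if
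\begin{equation}\label{eq:stable}
e(H)\Theta(\mu)+e(H')\Theta'(\mu')=0
\end{equation}
for all null pairs. Equivalently, $e(H)\Theta$ and $e(H')\Theta'$ are pulled back from the same function on the Chevalley quotient.

We define Fourier transforms on Lie algebras using $\psi$ and an invariant form, transported to inner forms, and we regard them as measures via the self-dual Haar measure. Waldspurger's theorem \cite{Wal97} (see also \cite{KV06}) says that for measures $\nu_j$ on the Lie algebras of inner forms $H_j$,
\begin{equation}\label{eq:wald}
\sum_j[\nu_j]=0\quad\Longleftrightarrow\quad\sum_je(H_j)[\wh\nu_j]=0.
\end{equation}

In place of the logarithm we use a quasi-logarithm $\lambda$ \cite[\S1.8]{KV06}, \cite[Appendix C]{BKV16}. On $G_\der$ it is the orthogonal projection of $g-1$ to $\Lie G_\der$, in a representation whose trace form is perfect modulo $p$. Our hypothesis on $p$ allows us to choose this representation invariant under all automorphisms, so $\lambda$ is compatible with inner twists. A topologically unipotent element of $G(F)$ is uniquely the product of one in $G_\der(F)$ and one in $Z(G)^\circ(F)$. On the latter factor, let $\lambda$ be any homeomorphism which induces the Moy--Prasad isomorphisms on all cosets of the filtration. Then $\lambda$ is a bijection from topologically unipotent to topologically nilpotent elements. It respects stable conjugacy, Haar measures, centralizers of semisimple elements and tori, and cosets of Moy--Prasad subgroups.

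\subsection{Topologically unipotent elements}
Let $s_j$ be finitely many elements of $M(F)$ or $M'(F)$, of order prime to $p$ and all conjugate in $M(\ol F)$. Let $H_j^0\subset\dots\subset H_j^d$ be the centralizers of $s_j$ in the corresponding twisted Levi sequence; these sequences are inner twists of one another. Let $y_j\in\cB(H^0_j)$, and let $\nu_j$ be a measure on $(H_j^0)_{y_j,0+}$ which is invariant under $(H_j^0)_{y_j,r_0/2}$. Put
\[
\nu_j^\sharp=\delta(s_j,y_j)^{-1}\,\theta_{y_j}^{-1}\cdot(\nu_j*dk),
\]
where $dk$ is the Haar probability measure of $(J_{y_j}^+)^{s_j}$.

\begin{lemma}\label{lem:unip}
If $\sum_j[\nu_j]=0$, then $\sum_je(H_j^0)e(H_j^d)[\nu_j^\sharp]=0$.
\end{lemma}

\begin{proof}
Drop $j$ from the notation. Let $\mathfrak v=(\n^i)^s$ and $r=r_i$, and put $\delta_i=[\mathfrak v_{y,r/2}:\mathfrak v_{y,r/2+}]^{1/2}$. Let $Q_i$ be Yu's group $(H^i,H^{i+1})_{y,(r+,r/2+)}$, with Haar probability measure $dq_i$. Define $\nu^0=\nu$ and $\nu^{i+1}=\delta_i^{-1}(\phi_i^{-1}\nu^i)*dq_i$. Then $\nu^\sharp=\phi_d^{-1}\nu^d$, and $\nu^i$ is invariant under $H^i_{y,r_i}$. Multiplication by the stable function $\phi_i^{-1}$ preserves linear relations among pushforwards. So it suffices to show that passing from $\mu=\phi_i^{-1}\nu^i$ to $\nu^{i+1}$ multiplies the coefficients of such a relation by $e(H^i)e(H^{i+1})$.

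For $m\in H^i_{y,0+}$ we have $\lambda(mQ_i)=\lambda(m)+\h^i_{y,r+}+\mathfrak v_{y,r/2+}$. Indeed, the term linear in $\mathfrak v$ lies in $\mathfrak v$ by $Z(G^i)$-equivariance, and the higher terms have depth greater than $r$. On the Lie algebra we therefore have
\[
\wh{\nu^{i+1}}=\delta_i^{-1}\,\wh\mu\otimes\mathbf 1_{\mathfrak v^*_{y,-r/2}}.
\]
The function $\wh\mu$ is supported in $X_i+\h^{i*}_{y,(-r)+}$ and invariant under $\h^{i*}_{y,0}$. For $\xi$ in its support, genericity says that $v\mapsto\mathrm{ad}^*(v)\xi$ maps $\mathfrak v_{y,t}$ isomorphically to $\mathfrak v^*_{y,t-r}$ for all $t$. By successive approximation, the action map
\[
(H^i,H^{i+1})_{y,(r,r/2)}\times(\xi+\h^{i*}_{y,0})\longrightarrow\xi+\h^{i*}_{y,0}+\mathfrak v^*_{y,-r/2}
\]
is surjective and preserves Haar probability measures. Hence $[\wh{\nu^{i+1}}]$ is $\delta_i^{-1}\mathrm{vol}(\mathfrak v^*_{y,-r/2})$ times the image of $[\wh\mu]$.

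The symplectic form identifies $\mathfrak v^*_{y,-r/2}$ with $\mathfrak v_{y,r/2}$, whose volume for the symplectic measure is $\delta_i$. The ratio of our measure to the symplectic one is unchanged by inner twisting. So the factor above is independent of $j$, and we conclude by applying \eqref{eq:wald} to $H^i$ and to $H^{i+1}$.
\end{proof}

\subsection{The main result}
A \emph{depth zero measure} on $M(F)$ is a linear combination of Haar measures on cosets $mM_{y,0+}$ with $m\in M_y$.

\begin{prop}\label{prop:stab}
If $(\Theta,\Theta')$ is a stable pair for $(G,G')$, then $(R\Theta,R\Theta')$ satisfies \eqref{eq:stable} for all null pairs of depth zero measures.
\end{prop}

\begin{proof}
We use the following standard fact. Let $P$ be a pro-$p$ group normalized by commuting elements $s$ and $u$, where $s$ has order prime to $p$ and $u$ is pro-$p$. Then
\begin{equation}\label{eq:coprime}
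P\times uP^s\longrightarrow suP,\qquad(k,v)\longmapsto ksvk^{-1}
\end{equation}
is surjective and preserves Haar probability measures.

Let $m=su$ be the topological Jordan decomposition of $m\in M_y$. Choose $y'\in\cB(M^s)$ near $y$ with $u\in M_{y',0+}$, and let $\nu$ be the Haar probability measure of $u(M_{y,0+})^s$. By \eqref{eq:coprime}, the Haar probability measure of $mM_{y,0+}$ has the same pushforward as $s\nu$. Put $P=M_{y,0+}J_{y'}$. By \eqref{eq:ind} we have $V_y=\Hom_P(\cS_{y'},V)$, so \eqref{eq:coprime} gives
\[
\Tr(m|V_y)=\int_{uP^s}\Theta_V(sv)\Tr\kappa_{y'}\bigl((sv)^{-1}\bigr)\,dv.
\]
The trace of $\kappa_{y'}$ vanishes unless $v\in u(M_{y,0+}J_{y'}^+)^s$, a subset of measure $\delta(s,y')^{-2}$. By Lemma~\ref{lem:trace},
\begin{equation}\label{eq:char}
\Tr(m|V_y)=\phi(s)^{-1}c(s)^{-1}\int\Theta_V(sv)\,d\nu^\sharp(v).
\end{equation}

A null pair of depth zero measures thus gives finitely many triples $(s_j,y_j,\nu_j)$, on groups $M_j\subset G_j$, with $\sum[s_j\nu_j]=0$. By uniqueness of the Jordan decomposition we may treat each geometric conjugacy class of the $s_j$ separately, and then $\sum[\nu_j]=0$ for the centralizers. By \eqref{eq:char} and Lemma~\ref{lem:unip}, it remains to show that
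\[
c(s_j)\,e(M_j)\,e(G_j)\,e(M_j^{s_j})\,e(G_j^{s_j})
\]
is independent of $j$. Compute $c(s_j)$ using stably conjugate elliptic maximal tori of the groups $M_j^{s_j}$. Its only factor which can depend on $j$ is the product of the $f(\alpha)$ over the symmetric roots of $G_j$ lying neither in $M_j$ nor in $G_j^{s_j}$. By Kottwitz's formula \cite[\S4]{Kal15}, for any maximal torus $T$ of a group $H$, the sign $e(H)\prod_{\alpha\ \mathrm{sym}}f(\alpha)$ is unchanged by stable conjugacy and inner twisting. Applying this to the four groups finishes the proof.
\end{proof}

\section{Stable combinations of depth zero supercuspidals}\label{s:zero}

In this section all tori $T$ are elliptic and maximally unramified maximal tori. Such a torus determines a vertex $y$ and an elliptic maximal torus $\ol T$ of the reductive quotient at $y$.

\subsection{Green functions}
For $T\subset H$, let $g_T^H$ be the measure of total mass $1$ on $\h_{y,0}$ whose density is proportional to the Green function of $\ol T$ on the nilpotent cone of $\ol H_y$. The following lemma is known for large $p$ \cite{KV06,DR09}. Our proof does not need regular elements in $\Lie\ol T(\F_q)$, which may fail to exist.

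\begin{lemma}\label{lem:green}
Let $H$ satisfy our standing hypotheses on $G$. If $(H',T')$ is the twist of $(H,T)$ by a cocycle in $T/Z(H)$, then $[g_T^H]=[g_{T'}^{H'}]$.
\end{lemma}

\begin{proof}
We induct on $\dim H_\der$. The center splits off, so assume that $H$ is semisimple and nontrivial. Choose the invariant form so that $\h_{y,0}$ and $\h_{y,0+}$ are dual. Let $\mathfrak t=\Lie\ol T(\F_q)$, of dimension $n>0$. Deligne--Lusztig induction from $\mathfrak t$ commutes with the unitary Fourier transform, up to the sign given by the $\F_q$-ranks of $\ol H_y$ and $\ol T$; see \cite[Chapter 6]{Let05} and \cite[Appendix A]{KV06}. The Green function is induced from the characteristic function of $0$. Hence
\[
e(H)\,\wh{g_T^H}=\pm q^{n/2}f_T,
\]
where $f_T$ is the measure of mass $1$ induced from the constant function, and the sign is the same for $H'$.

Lift each $\ol Y\in\mathfrak t$ to an integral element $Y$ of the Lie algebra of the unramified part of $T$ on which each root is zero or a unit. The character formula for Deligne--Lusztig induction and Hensel's lemma show that $[f_T]$ is the average, over $\ol Y$, of the pushforwards of the translates $Y+g_T^{Z_H(Y)}$. By induction, the terms with $\ol Y\neq0$ are the same for $H$ and $H'$.

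By \eqref{eq:wald}, the rule $[\nu]\mapsto e(H)[\wh\nu]$ defines a linear operator $\mathcal F$ on the span of all pushforwards, and $\mathcal F^4=1$. We have shown that $D=[g_T^H]-[g_{T'}^{H'}]$ satisfies $\mathcal FD=\pm q^{-n/2}D$. So $D=0$.
\end{proof}

\begin{cor}\label{cor:DL}
If $\Theta$ is a stable virtual character of $M(F)$, then $\langle\Theta^{M_{y,0+}},R_T(\theta)\rangle$ depends only on the stable conjugacy class of $(T,\theta)$.
\end{cor}

\begin{proof}
By the Deligne--Lusztig character formula and \eqref{eq:coprime}, the pairing is the average over $s\in\ol T(\F_q)$ of $\theta(s)^{-1}\int\Theta(s\lambda^{-1}(Y))\,dg_T^{M^s}(Y)$. Here $s$ is identified with its Teichm\"uller lift. Apply Lemma~\ref{lem:green} to $M^s$.
\end{proof}

For the rest of this section $M$ is quasi-split, and $y_0$ is the absolutely special vertex defined by an $F$-pinning. Every stable class of our tori has a member with vertex $y_0$ \cite[\S3.4]{Kal19}. A \emph{positive sum} means a nonempty finite combination of irreducible characters with positive coefficients.

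\begin{lemma}\label{lem:y0}
Let $\Theta$ be a stable positive sum of depth zero supercuspidals. Then $\langle\Theta^{M_{y_0,0+}},R_T(\theta)\rangle\neq0$ for some pair $(T,\theta)$ with vertex $y_0$.
\end{lemma}

\begin{proof}
Each $\Theta^{M_{y,0+}}$ is a nonnegative combination of cuspidal characters, and for some vertex $y$ its degree is positive. The regular character is a combination of Deligne--Lusztig characters, so one of them pairs nontrivially with $\Theta^{M_{y,0+}}$. Its torus is elliptic by cuspidality. Now use Corollary~\ref{cor:DL}.
\end{proof}

\subsection{The singular case}

\begin{thm}\label{thm:singular}
If $M$ is quasi-split, then no positive sum of singular depth zero supercuspidal representations of $M(F)$ is stable.
\end{thm}

\begin{proof}
Suppose that $\Theta$ is such a stable sum, and take $(T,\theta)$ as in Lemma~\ref{lem:y0}.

\emph{Step 1. An affine Weyl group.} The character $\theta$ is $F$-singular. At the vertex $y_0$, this means that the connected centralizer $C$ of $\theta$ in the dual group of $\ol M_{y_0}$ is not a torus \cite[\S3.1]{Kal21b}. Let $W\ne1$ be its Weyl group.

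Consider the reduced apartment of $T$ over $F^{\mathrm{unr}}$, with origin $y_0$ and Frobenius $\mathrm{Fr}$. Let $W_\theta$ be generated by the reflections in those affine roots whose coroots are orthogonal to $\theta$. The coroot of a wall through $y_0$ is an integer multiple of the coroot of any parallel wall. So $y_0$ is a special point for $W_\theta$, and $W_\theta=Q\rtimes W$, where $Q$ is the coroot lattice of a reduced root system $\Phi$ with Weyl group $W$.

Each element of $W_\theta\mathrm{Fr}$ with a unique fixed point $y$ defines a torus with vertex $y$, carrying the character $\theta$. The connected centralizer of $\theta$ in the dual of $\ol M_y$ has as Weyl group the stabilizer $W_y$ of $y$ in $W_\theta$. The stable class of the pair depends only on the linear part $w\in W\mathrm{Fr}$. By Corollary~\ref{cor:DL}, its pairing with $\Theta$ is therefore a number $t(w)$. Put $t(w)=0$ if $w$ is not elliptic.

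\emph{Step 2. Two properties of $t$.} By Lusztig's Jordan decomposition \cite{Lus88}, the multiplicities of an irreducible character in the Deligne--Lusztig characters of its series are, up to a sign depending only on the series, those of a nonempty sum of unipotent characters of the connected centralizer. If the character is cuspidal, then so are these. Applying this at $y_0$ and at the other vertices gives the following.
\begin{itemize}
\item[(A)] $t(w)=\pm\sum_uc_u\langle u,R_w^C(1)\rangle$, where $u$ runs over the cuspidal unipotent characters of $C$, and the $c_u\geq0$ are not all zero.
\item[(B)] If $w$ is elliptic, $y\in(1-w)^{-1}Q$, and groups of type $(W_y,w)$ have no cuspidal unipotent character, then $t(w)=0$.
\end{itemize}
Fix one $\mathrm{Fr}$-simple factor of $\Phi$, and sum $t$ against $\deg R_w(1)$ in the other factors. This preserves (A) and (B), as does undoing a restriction of scalars. So we may assume that $\Phi$ is irreducible, of rank $n$.

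Let $D_u(v)$ be the generic degree of $u$ divided by the prime-to-$p$ part of the order polynomial of the corresponding simple group. Since degrees are determined by uniform projections, (A) gives
\[
D(v):=\frac1{|W|}\sum_w\frac{t(w)}{\det(v-w)}=\pm\sum_uc_uD_u(v).
\]
We now use the list of cuspidal unipotent characters and their degrees \cite[\S\S13.7--13.9]{Car85}. A group with an untwisted factor of type A has none. Write $\Phi_m$ for the cyclotomic polynomials.

\emph{Step 3. Classical types and $\mathrm E_7$.} Here all the $D_u$ are equal, and they have a pole of order $n$ at $v=-1$. For instance, in types $\mathrm B_n$ and $\mathrm C_n$ with $n=a^2+a$ the denominator is $\prod_{i=1}^{2a}(v^i+1)^{2a+1-i}$, and in types $\mathrm D_n$ and ${}^2\mathrm D_n$ with $n=a^2$ it is $\prod_{i=1}^{2a-1}(v^i+1)^{2a-i}$. Hence $-1\in W\mathrm{Fr}$ and $t(-1)\neq0$. Let $\alpha\in\Phi$ be long, and put $y=\alpha^\vee/2$. Then $\{\pm\alpha\}$ is a component of the root system of $W_y$, stable under $-1$. This contradicts (B).

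\emph{Step 4. The remaining types.} In types $\mathrm G_2$, ${}^3\mathrm D_4$, $\mathrm F_4$, $\mathrm E_6$, ${}^2\mathrm E_6$ and $\mathrm E_8$, a non-special Frobenius-stable maximal parahoric either has an untwisted factor of type A, possibly over an extension field, or has type $\mathrm B_4$, ${}^2\mathrm D_5$ or $\mathrm D_8$. None of these has a cuspidal unipotent character. So if $t(w)\neq0$, then by (B) the lattice $(1-w)^{-1}Q$ lies in the coweight lattice $P$. Therefore
\[
\det(1-w)\leq|(P/Q)^{\mathrm{Fr}}|.
\]
In type $\mathrm E_6$ the bound is $3$. But the two $D_u$ are equal and have a triple pole along $\Phi_3$, which requires some $w$ with $t(w)\ne0$ and $\det(1-w)=27$.

In the other types the bound is $1$, so $D$ has no pole along $\Phi_m$ when $m$ is a prime power. Each $D_u$ is a positive multiple of $v^a$ divided by a product of $\Phi_m$ with $m\geq2$, where $a$ depends only on the type. Thus the $D_u$ have the same sign on $(-1,0)$, and their poles at $-1$ cannot cancel. So $c_u=0$ unless $D_u$ is regular at $-1$. This leaves the following characters:
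\[
\begin{array}{c|c|c}
\text{pole along }\Phi_3&\text{pole along }\Phi_4&\text{pole along }\Phi_5\\ \hline
\mathrm G_2[\theta^{\pm1}],\ \mathrm F_4[\theta^{\pm1}],\ {}^2\mathrm E_6[\theta^{\pm1}]&\mathrm F_4[\pm i],\ \mathrm E_8[\pm i]&\mathrm E_8[\zeta^j]\quad(1\le j\le4)
\end{array}
\]
Each has a pole along only one of $\Phi_3,\Phi_4,\Phi_5$, and characters of the same type in the same column have the same degree. So these poles cannot cancel either. Hence all the $c_u$ vanish, contradicting (A).
\end{proof}

\subsection{The non-singular case}

\begin{lemma}\label{lem:ns}
Let $M$ be quasi-split. Any two stable positive sums of non-singular depth zero supercuspidals with the same Kaletha parameter have a constituent in common.
\end{lemma}

\begin{proof}
Both sums have a constituent induced from $M_{y_0}$, by Lemma~\ref{lem:y0}, and both are invariant under $M_{\mathrm{ad}}(F)$. So it suffices to show that two such constituents are conjugate under $M_{\mathrm{ad}}(F)$.

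Their pairs $(T,\theta)$, where $\theta$ is now a character of $T(F)$, are stably conjugate \cite[\S4.1]{Kal21b}. Since $y_0$ is special over $F^{\mathrm{unr}}$, the conjugating element can be taken in its parahoric, and Lang's theorem makes it rational. So we may assume that the pairs are equal. For the same reason $M_{y_0}=T(F)M_{y_0,0}$. The two constituents are then induced from summands of a representation of $M_{y_0}$ which extends $\pm R_T(\theta)$ and is normalized by $T_{\mathrm{ad}}(F)_0$ \cite[\S\S2--3]{Kal21b}. The reductive quotient of $M_{\mathrm{ad}}$ at $y_0$ is adjoint. Hence, by \cite{Lus88}, the representation $\pm R_T(\theta)$ is multiplicity free and $T_{\mathrm{ad}}(F)_0$ permutes its constituents transitively. The same then holds for the summands of its extension.
\end{proof}

\section{Calculation of Fargues--Scholze parameters}\label{s:calc}

\subsection{Stability of excursion operators}
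A function $z$ on the variety of semisimple L-parameters gives an element of the Bernstein center of each inner form, acting on $V$ by $z(\FS(V))$. Hansen \cite{Han26} proves that these elements preserve stable tempered characters and commute with their transfer to extended pure inner forms. The same follows for all inner forms: embed $G$ in a group $G_1$ with connected center such that $G_1(F)=Z(G_1)(F)G(F)$ for every inner form (a $z$-embedding), and extend central characters. Stable tempered characters detect null pairs \cite{Art96}. Hence \emph{convolution by $z$ preserves null pairs}. It also preserves cuspidal measures, that is, those with zero trace on properly induced representations.

\begin{lemma}\label{lem:formal}
For a semisimple parameter $\rho$, let $\Theta_\rho=\sum d(V)\Theta_V$, where $V$ runs over the discrete series of $G(F)$ with $\FS(V)\sim\rho$ and $d(V)$ is the formal degree. Define $\Theta'_\rho$ for $G'$ likewise, using compatible Haar measures. Then $(\Theta_\rho,\Theta'_\rho)$ is stable.
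\end{lemma}

\begin{proof}
The sums are finite by (CF3). By \cite[Theorems 6.1, 6.2]{Art96}, it suffices to check \eqref{eq:stable} on a null pair $(\mu,\mu')$ of cuspidal measures. Choose $z$ equal to $1$ at $\rho$ and to $0$ at the other parameters of the finitely many discrete series on which $\mu$ or $\mu'$ has nonzero trace. By the Plancherel formula, $\Theta_\rho(\mu)$ is the density of $z*\mu$ at the identity, and similarly for $\mu'$. For any null pair, the densities at the identity, weighted by Kottwitz signs, sum to zero \cite[Proposition 2]{Kot88}.
\end{proof}

\begin{lemma}\label{lem:project}
Let $(\Theta,\Theta')$ be a stable pair for $(G,G')$ with nonnegative coefficients. Let $\Theta_0$ and $\Theta'_0$ be the parts of $R\Theta$ and $R\Theta'$ with a given Fargues--Scholze parameter $\rho_0$. If their constituents are all supercuspidal and $\Theta_0\neq0$, then $\Theta'_0$ is a stable positive sum.
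\end{lemma}

\begin{proof}
Choose $z$ for $M$ equal to $1$ at $\rho_0$, and to $0$ at the other parameters occurring in $R\Theta$ or $R\Theta'$ and at all parameters which are not tame. Let $(\mu,\mu')$ be a null pair of cuspidal measures. By (CF3), the cuspidal measure $z*\mu$ has zero trace on representations of positive depth. By \cite{Kaz86} and \cite[III.4]{SS97}, it has the same traces and orbital integrals as a combination of Euler--Poincar\'e measures of depth zero representations. This combination is a depth zero measure. The same holds for $z*\mu'$.

Since $\Theta_0(\mu)=R\Theta(z*\mu)$, Proposition~\ref{prop:stab} shows that $(\Theta_0,\Theta'_0)$ satisfies \eqref{eq:stable} for $(\mu,\mu')$. Thus $\Theta'_0$ is stable on the elliptic set, and hence stable \cite[Theorem 6.1]{Art96}. On that set it agrees up to sign with $\Theta_0$, which is nonzero there by the orthogonality relations. So $\Theta'_0\neq0$.
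\end{proof}

\subsection{The main calculation}\label{ss:calc}
We now drop the assumptions on $G_\der$ and $\Xi$. A \emph{$\D$-pair} $(V,\pi)$ consists of an irreducible representation $V$ of $G(F)$ or $G'(F)$ and an irreducible subquotient $\pi$ of $R(V)$.

\begin{thm}\label{thm:pairs}
Let $(V,\pi)$ be a $\D$-pair. There is a Levi subgroup $L^0\subset M'$ and a non-singular depth zero supercuspidal representation $\sigma$ of $L^0(F)$ such that $\FS(\pi)\sim\ld j_{L^0,M}\circ\FS(\sigma)$. For every such $(L^0,\sigma)$ we have
\[
\FS(V)\sim\ld j_{L,G}\circ\FS(\pi(\D_L,\sigma))\qquad\text{and}\qquad\ld j_\D\circ\FS(\pi)\sim\ld j_{L,G}\circ\Kal(\pi(\D_L,\sigma)).
\]
\end{thm}

\begin{proof}
The second relation is Proposition~\ref{prop:levi}(2). For the rest, inflation to a tame $z$-extension is compatible with all the constructions and is injective on conjugacy classes of parameters. A representation whose parameter comes from the original group is an inflation, by compatibility with central characters. We may also twist by unramified characters of $G(F)$. So we may assume that we are in the setting of \S\ref{ss:pairs}, and that $V$ is a representation of $G(F)$.

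We first find one $(L^0,\sigma)$ which gives both $\rho=\FS(V)$ and $\rho_0=\FS(\pi)$, by induction on the dimension of $M$. Suppose that some $\D$-pair $(V_1,\pi_1)$ with parameters $(\rho,\rho_0)$ has $\pi_1$ not supercuspidal. Choose a proper parabolic $P^0=L^0U^0$ and an irreducible subquotient $\pi_2$ of $r_{P^0}\pi_1$. By Proposition~\ref{prop:levi}(1) and exactness, $\pi_2$ is a subquotient of $R_L(V_2)$ for some irreducible subquotient $V_2$ of $r_PV_1$. The parameters of $(V_2,\pi_2)$ induce $(\rho,\rho_0)$. The pair $(L,L^0)$ transfers to a pair of Levi subgroups of $(G',M')$, and the induction hypothesis applies to it.

Otherwise, Lemma~\ref{lem:project} applies to $(\Theta_\rho,\Theta'_\rho)$ and $\rho_0$. Indeed, $V$ is supercuspidal by Proposition~\ref{prop:R}, so $\pi$ occurs in $\Theta_0$. We obtain a stable positive sum $\Theta'_0$ of depth zero supercuspidals of $M'(F)$. By Theorem~\ref{thm:singular}, one of its constituents $\sigma$ is non-singular. It has parameter $\rho_0$, and $\pi(\D,\sigma)$ has parameter $\rho$ by Proposition~\ref{prop:R}.

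Now let $(L^0_1,\sigma_1)$ be another choice giving $\rho_0$. By (CF2), both Levi subgroups are minimal among those through which $\rho_0$ factors. Since $M'$ is quasi-split, after conjugating by $M'(F)$ we may assume that $L^0_1=L^0$ and $\FS(\sigma_1)\sim\FS(\sigma)$ in $\ld L^0$ \cite[Proposition 3.6]{Bor79}. All representations of $L^0(F)$ with this irreducible parameter are non-singular supercuspidal. Apply Lemmas~\ref{lem:formal} and \ref{lem:project} with $L$ in place of both $G$ and $G'$, once for $\FS(\pi(\D_L,\sigma))$ and once for $\FS(\pi(\D_L,\sigma_1))$. By (CF1) and Lemma~\ref{lem:ns}, the two resulting sums share a constituent $\sigma_2$. So both parameters are that of $\pi(\D_L,\sigma_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
First let $k=\ol\Q_\ell$, and let $\D$ be the wild datum of $\Psi$ with $\chi=\chi''$. Then $(\pi(\Psi),\pi_0)$ is a $\D$-pair and $\Red(\Psi)\sim\ld j_\D\circ\FS(\pi_0)$. Part (1) is Theorem~\ref{thm:pairs} with $\pi^{\mathrm{ns}}=\pi(\D_L,\sigma)$, and the corollary follows at once.

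The torus $T$ of $\sigma$ is maximally unramified in $M'$, and $Z_L(T_0)=Z_{G'}(T_0)$. Under the hypothesis of (2), it is maximally unramified in $L$. So Theorem~\ref{thm:pairs} and (CF1) give, for every $\D$-pair $(V,\pi)$,
\begin{equation}\label{eq:final}
\FS(V)|_{W_{F_N}}\sim\ld j_\D\circ\FS(\pi)|_{W_{F_N}},
\end{equation}
with $N=1$ in the situation of (2). This proves (2) and (3) in characteristic $0$.

Now let $k=\ol\F_\ell$, and form $\D$ from the Teichm\"uller lifts of the $\phi_i$. By \cite[Corollary 8.4.1 and the proof of Lemma 9.4.3]{CF26b}, the representation $\pi(\Psi)$ is a subquotient of the reduction of a lattice in an irreducible $\ol\Q_\ell$-representation $V$. Frobenius reciprocity gives $\pi_0\subset R(\pi(\Psi))$. Since $R$ is exact and commutes with reduction, $\pi_0$ is a subquotient of the reduction of some irreducible subquotient $\pi$ of $R(V)$. Reduce \eqref{eq:final} modulo $\ell$, using \cite[Lemma 9.1.1]{CF26b}.
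\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Suppose that $\rho(V)\not\sim\FS(V)$ for a representation $V$ of a group of minimal dimension, which we rename $G$. Then every representation of an inner form of $G$ with the same values of $\rho$ and $\FS$ as $V$ is a singular supercuspidal. Write $V=\pi(\D,\sigma)$, and pass to the setting of \S\ref{ss:pairs} by inflating and twisting. By hypothesis, the $\rho(V)$-component of the pair of Lemma~\ref{lem:formal} for $\FS(V)$ is a stable pair $(\Theta,\Theta')$, and $V$ occurs in it. The constituents of $R\Theta$ and $R\Theta'$ are supercuspidal by Proposition~\ref{prop:levi}(1). They are singular by Proposition~\ref{prop:R} and (CF2). Lemma~\ref{lem:project}, with $\rho_0=\FS(\sigma)$, now contradicts Theorem~\ref{thm:singular}.
\end{proof}

\begin{thebibliography}{AFMO24}
\bibitem[AFMO24]{AFMO24} J.~Adler, J.~Fintzen, M.~Mishra, K.~Ohara, \emph{Reduction to depth zero for tame $p$-adic groups via Hecke algebra isomorphisms}, arXiv:2408.07805.
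\bibitem[Art96]{Art96} J.~Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
\bibitem[BKV16]{BKV16} R.~Bezrukavnikov, D.~Kazhdan, Y.~Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. 22 (2016).
\bibitem[Bor79]{Bor79} A.~Borel, \emph{Automorphic $L$-functions}, Proc. Sympos. Pure Math. 33, Part 2 (1979).
\bibitem[Car85]{Car85} R.~Carter, \emph{Finite groups of Lie type}, Wiley, 1985.
\bibitem[CF26a]{CF26a} S.~Cotner, T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I}, arXiv:2609.16381.
\bibitem[CF26b]{CF26b} S.~Cotner, T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II}, arXiv:2609.16387.
\bibitem[DF26]{DF26} J.-F.~Dat, J.~Fintzen, \emph{Parametrization and reduction to depth zero of $\ol\Z[1/p]$-blocks of tame $p$-adic groups}, arXiv:2602.12333.
\bibitem[DR09]{DR09} S.~DeBacker, M.~Reeder, \emph{Depth-zero supercuspidal $L$-packets and their stability}, Ann. of Math. 169 (2009).
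\bibitem[FK26]{FK26} J.~Fintzen, T.~Kaletha, \emph{Supercuspidal representations and types via double covers and the Fourier--Weil representation}, arXiv:2611.31396.
\bibitem[FKS23]{FKS23} J.~Fintzen, T.~Kaletha, L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).
\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Fu25]{Fu25} C.~Fu, \emph{Stability of elliptic Fargues--Scholze $L$-packets}, arXiv:2501.00652.
\bibitem[Fu26]{Fu26} C.~Fu, \emph{Depth-zero local Langlands via shtukas in mixed characteristic}, arXiv:2610.16445.
\bibitem[G\'er77]{Ger77} P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra 46 (1977).
\bibitem[Han26]{Han26} D.~Hansen, \emph{Excursion operators and the stable Bernstein center}, Forum Math. Pi 14 (2026).
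\bibitem[HKW22]{HKW22} D.~Hansen, T.~Kaletha, J.~Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
\bibitem[Kal15]{Kal15} T.~Kaletha, \emph{Epipelagic $L$-packets and rectifying characters}, Invent. Math. 202 (2015).
\bibitem[Kal19]{Kal19} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019).
\bibitem[Kal21a]{Kal21a} T.~Kaletha, \emph{On $L$-embeddings and double covers of tori over local fields}, arXiv:1907.05173.
\bibitem[Kal21b]{Kal21b} T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.
\bibitem[Kaz86]{Kaz86} D.~Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem[Kot88]{Kot88} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem[Kud94]{Kud94} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).
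\bibitem[KV06]{KV06} D.~Kazhdan, Y.~Varshavsky, \emph{Endoscopic decomposition of certain depth zero representations}, Progr. Math. 243 (2006).
\bibitem[KY17]{KY17} J.-L.~Kim, J.-K.~Yu, \emph{Construction of tame types}, Progr. Math. 323 (2017).
\bibitem[Lan21]{Lan21} T.~Lanard, \emph{Equivalence of categories between coefficient systems and systems of idempotents}, Represent. Theory 25 (2021).
\bibitem[Let05]{Let05} E.~Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. 1859 (2005).
\bibitem[LS87]{LS87} R.~Langlands, D.~Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[Lus88]{Lus88} G.~Lusztig, \emph{On the representations of reductive groups with disconnected centre}, Ast\'erisque 168 (1988).
\bibitem[Mis26]{Mis26} M.~Mishra, \emph{The local Langlands correspondence for tamely ramified groups}, arXiv:2612.18603.
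\bibitem[MP96]{MP96} A.~Moy, G.~Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. 71 (1996).
\bibitem[SS97]{SS97} P.~Schneider, U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Wal97]{Wal97} J.-L.~Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997).
\bibitem[Yu01]{Yu01} J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).
\end{thebibliography}

\end{document}
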